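\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem*{fact}{Fact}
\newcommand{\C}{\mathbf C}
\newcommand{\D}{\mathbb D}
\newcommand{\U}{\mathbb U}
\newcommand{\Q}{{}^*\mathbf Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pa}[2]{\medskip\noindent #1) {\bf #2.}\par\smallskip}
\title{On Brody curves of maximal growth in projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Lang's conjecture for Brody curves of maximal growth, in every
dimension: a projective variety containing such a curve has a subvariety of
positive dimension which is not of general type. This comes from the second
main theorem conjectured by Griffiths and Vojta, with truncation at level one,
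which we establish for stationary Brody curves.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the conjectures of Green, Griffiths, Lang and Vojta for
Brody curves. Let $X\subset P^N(\C)$ be a projective variety. A holomorphic map
$f:\C\to X$ is a Brody curve when $0<\sup\|f'\|<\infty$. By Brody's lemma
\cite{Br}, $X$ is Kobayashi hyperbolic exactly when it contains no such curve.
Lang \cite{L} conjectured that this holds as soon as all the subvarieties of $X$
(of positive dimension, $X$ included) are of general type.

For a hermitian line bundle $L$, put
$$T_L(r)=\int_\C\log^+\frac r{|z|}\ f^*c_1(L),\qquad T=T_{\mathcal O(1)}.$$
A Brody curve satisfies $T=O(r^2)$. Following Da Costa and Duval \cite{DD}, we
say that it has \emph{maximal growth} if $\limsup T/r^2>0$. Elliptic functions
and lines in abelian varieties are the first examples. For these curves the
natural remainder is $o(r^2)$, and \cite{DD} gives a second main theorem with
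this remainder for hyperplanes of $P^n(\C)$. On an arbitrary manifold $X$ with a
simple normal crossing divisor $D$, Griffiths and Vojta predict that
$T_{K_X+D}\le\overline N_D+o(T)$ for Zariski dense curves, outside exceptional
radii. Here $\overline N_D$ is the counting function of $f^{-1}(D)$ without
multiplicities. This contains the conjecture of Green and Griffiths \cite{GG},
hence that of Lang.

For surfaces, after the work of McQuillan \cite{M}, these conjectures have just
been proved by Guo, Hou and Xie \cite{GHX2,GHX3}. In higher dimension they are
open. The known cases require a special structure, such as a map to a
semiabelian variety, or concern generic hypersurfaces \cite{Bt,GHX1}. We assume
nothing on the variety, and work instead at the scale $r^2$.

Call \emph{limit current} of $f$ any limit, along a sequence $r_j\to\infty$, of
the currents $\phi\mapsto r^{-2}\int\log^+(r/|z|)\,f^*\phi$. Maximal growth
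means that one of them is nonzero. Our first result is the following.

\begin{theorem}
Let $f$ be a Brody curve of maximal growth in a projective variety $X$. Then
some nonconstant limit of translates of $f$ has a Zariski closure of Kodaira
dimension $\le0$. Moreover every limit current of $f$ is carried by countably
many subvarieties of positive dimension which are not of general type.
\end{theorem}

So in a variety of general type the area of $f$ concentrates, up to $o(r^2)$, on
proper subvarieties. We also get Lang's conjecture at maximal growth.

\begin{corollary}
If all the subvarieties of $X$ are of general type, every Brody curve in $X$
satisfies $T=o(r^2)$.
\end{corollary}

We turn to value distribution. Now $X$ is smooth and $D$ has simple normal
crossings.

\begin{theorem}
Let $f$ be a Brody curve in $X$ not contained in $D$, and $S$ a limit current of
$f$ along $(r_j)$. There is a countable union $\Sigma$ of proper subvarieties
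such that $S_0=\mathbf 1_{X\setminus\Sigma}\,S$ is closed and
$$S_0\cdot(K_X+D)\le\liminf\overline N_D(r_j)/r_j^2 .$$
In particular $T_{K_X+D}\le\overline N_D+o(r^2)$ if no limit current of $f$
charges a hypersurface.
\end{theorem}

Both results come from a statement on \emph{stationary curves}. By this we mean
a probability measure $P$ on the compact space of holomorphic maps $g:\C\to X$
with $\|g'\|\le1$, which is invariant and ergodic under translations (see
\cite{Ts}). Let $T_P(L)$ be the mean of $g^*c_1(L)$ per unit area, and
$\overline n_P(D)$ the mean number of points of $g^{-1}(D)$ per unit area.

\begin{theorem}
Let $P$ be a stationary curve which is almost surely Zariski dense in $X$. Then
$T_P(K_X+D)\le\overline n_P(D)$. More generally $T_P(L)\le\overline n_P(D)$ for
every line bundle $L$ with a nonzero map to $\Omega^p_X(\log D)$.
\end{theorem}

Together with results of Ein \cite{E} and of Pacienza and Rousseau \cite{PR},
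the proof gives an inequality for all Brody curves in projective space.

\begin{corollary}
Let $D\subset P^n(\C)$ be a very general hypersurface of degree $d>2n$. Every
Brody curve not contained in $D$ satisfies $(d-2n)\,T\le\overline N_D+o(r^2)$.
\end{corollary}

Let us be clear about the limits of these results. They say nothing on curves
with $T=o(r^2)$, and Theorem 1 does not assert that $f$ itself is degenerate. The
full conjectures remain open.

As in \cite{DD}, the proof starts by rescaling potentials by $r^{-2}$. This gives
a product formula on the differential field of a stationary curve. We then show
that no space of differential forms of this field has positive degree. Forms
satisfying no linear differential equation are treated with two known ideas. One
is the algebraicity criterion of Bost \cite{Bo} and Bogomolov--McQuillan
\cite{BM}. The other is Demailly's count of jet differentials \cite{De}, in the
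form outlined in \cite[\S1.4]{GHX3} after work of OpenAI: balanced monomials,
finitely many bases and one auxiliary polynomial. The remaining forms define a
singular foliation of arbitrary rank. As in \cite{M,GHX2}, one must show that its
conormal bundle is not positive. We do so without resolving its singularities,
through a residue theorem and a uniform bound on residues (Lemmas 3 to 5). This
is the main new part.

\section{Theorems 1, 2 and 3}

\pa{a}{The field of a stationary curve}

Fix a stationary curve $P$, and a countable algebraically closed field
$k\subset\C$ over which the varieties, bundles and maps at hand are defined. The
algebraic differential equations over $k$ satisfied by the affine coordinates of
$g$ form an ideal in a countable ring. By ergodicity this ideal is almost surely
constant. We obtain a countable, finitely generated differential field
$(K,\partial)$. For almost every $g$ it is the field generated over $k$ by the
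coordinates of $g$ and their derivatives.

Expansion at $0$ gives an embedding $K\to\C((t))$, hence a valuation $v$ with
ring $O_v$. When $v$ is nontrivial we call $g$ a \emph{place} and denote it by
$v$. The measure of a set of places is the mean number, per unit area, of points
$z$ such that $g(z+\cdot)$ belongs to it. Integrals in $v$ refer to this
$\sigma$-finite measure. Since $K$ is countable, all the functions of $v$ below
are measurable.

\begin{lemma}
Let $a$ be a nonzero holomorphic section of $g^*L$, uniformly bounded, which
depends measurably and equivariantly on $g$. Its mean number of zeros per unit
area is $T_P(L)$. For $h\in K^*$ the function $v(h)$ is integrable and
\begin{equation}\label{prod}\int v(h)=0.\end{equation}
\end{lemma}

\begin{proof}
Put $u=\log\|a\|$. By stationarity $R^{-2}u(Rz)$ tends to $0$ in measure, hence
almost everywhere along a subsequence. These functions are bounded above and
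their Laplacians are bounded below. So almost surely they tend to $0$ in
$L^1_{\rm loc}$, and their Laplacians tend to $0$. The ergodic theorem gives the
first assertion. By Cauchy's estimates, $h$ is the quotient of two such sections
of some $g^*\mathcal O(m)$.
\end{proof}

\pa{b}{Degrees}

A \emph{bundle} is a finite dimensional $K$-space $W$ with an $O_v$-lattice $W_v$
at almost every place. We require that the elementary divisors of $W_v$, with
respect to a fixed basis, have integrable orders. The \emph{degree} of $W$ is the
integral of the order in $\det W_v$ of a generator of $\det W$. It is well
defined by \eqref{prod}, and additive for subspaces and quotients. The slope is
$\deg W/\dim W$. We write $\mu_{\max}$ for the largest slope of a subspace and
$\mu_{\min}$ for the smallest slope of a quotient. A \emph{morphism} is a linear
map sending lattices into lattices. It vanishes if $\mu_{\min}$ of its source
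exceeds $\mu_{\max}$ of its target.

We use two facts, valid over any countable field of characteristic $0$ with a
product formula and no archimedean place \cite[Chapters 4 and 7]{CM}. First, $W$
has a subspace $W'\ne0$ with $\mu_{\min}(W')=\mu_{\max}(W)$. Second,
\begin{equation}\label{tens}
\mu_{\max}(W_1\otimes W_2)\le\mu_{\max}(W_1)+\mu_{\max}(W_2).
\end{equation}

Let $\Omega=\Omega_K$ be the space of K\"ahler differentials (always over $k$),
and $\nabla$ the Lie derivative along $\partial$. At a place, a form $\omega$
expands as a Laurent series with coefficients in $\Omega_\C\oplus\C\,dt$, by the
rule
$$d\Big(\sum c_jt^j\Big)=\sum t^j\,dc_j+\sum jc_jt^{j-1}dt.$$
Let $v(\omega)\in\mathbf Z\cup\{\infty\}$ be the order of this series, and
likewise for $p$-forms. It is bounded below by an integrable function. Put
$\Omega_v=\{v(\omega)\ge0\}$. This module is stable under $\nabla$, which acts by
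differentiating the series in $t$.

\begin{lemma}
Let $F\subset K$ be an extension of $k$ with $v(F^*)=\mathbf Z$ or $0$, and
$A=O_v\cap F$. Then $\Omega_F\cap\Omega_v=A\,dA$. Forms of this module which are
independent modulo the maximal ideal have constant terms independent over $\C$.
\end{lemma}

\begin{proof}
Modulo the maximal ideal, $A\,dA$ is spanned by the differentials of a
uniformizer (if there is one) and of lifts of a transcendence basis of the
residue field. Their constant terms are independent over $\C$. So a form of
$A\,dA$ with positive order is divisible in $A\,dA$ by the uniformizer. Both
assertions follow.
\end{proof}

This applies to $K$, because $\partial$ lowers nonzero orders by one. Equip a
finite dimensional $W\subset\Omega$ with $W_v=W\cap\Omega_v$, and let $\sigma$
generate $\det W$. By Lemma 2, $W$ is a bundle exactly when $v(\sigma)$ is
integrable, and then $\deg W=\int v(\sigma)$.

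\begin{proposition}
Every finite dimensional subspace of $\Omega$ is a bundle of degree $\le0$.
\end{proposition}

We postpone the proof to Section 2 and deduce the theorems.

\pa{c}{Theorem 3}

Let $Y$ be a smooth projective variety over $k$ with $k(Y)\subset K$. Each place
gives an arc in $Y$. For a line bundle $L$ with a nonzero rational section $s$,
let $v(s)$ be the order of $s$ along this arc and put $\deg L=\int v(s)$. This is
$\ge0$ if $L$ is effective.

Suppose that $L\to\Omega_Y^p(\log D)$ is nonzero, and let $\alpha$ be the image
of $s$. The expansion of a logarithmic $p$-form has at most a simple pole, since
the polar part of each $dx/x$ is a multiple of $dt/t$. So $v(\alpha)\ge v(s)-1$
at the places centered on $D$, and $v(\alpha)\ge v(s)$ at the others. The
Proposition and \eqref{tens} give $\int v(\alpha)\le0$. Therefore
\begin{equation}\label{smt}
\deg L\le\text{measure of the set of places centered on }D.
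\end{equation}
For $Y=X$ we have $\deg L=T_P(L)$, by Lemma 1 for very ample bundles and then by
additivity. This proves Theorem 3. Note that we only used that $g$ lies in no
proper subvariety defined over $k$.

\pa{d}{Theorems 1 and 2}

We may assume $\|f'\|\le1$. Average the Dirac masses at the translates
$f(z+\cdot)$ with the weight $\frac2{\pi r_j^2}\log^+(r_j/|z|)$. A subsequence
converges to an invariant probability measure $P$ on the closure of the orbit of
$f$. Then $S(\phi)$ is $\frac\pi2$ times the mean of $g^*\phi$ per unit area. We
decompose $P$ into ergodic components.

Consider a component made of nonconstant curves. Let $Y$ be a resolution of the
Zariski closure of $g$ over $k$. By \eqref{smt}, $\deg K_Y\le0$. The hyperplane
class $H$ has positive degree, so no $mK_Y-H$ is effective, and $Y$ is not of
general type. There are only countably many subvarieties over $k$. This gives the
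second part of Theorem 1.

If $f$ has maximal growth, such a component exists for a suitable $(r_j)$. By
ergodicity the Zariski closure of $g$ over $\C$ is almost surely constant. We
enlarge $k$ so that it is defined over $k$. Suppose that $mK_Y$ has two
independent sections $s_0,s_1$. Since $\deg K_Y\le0$, almost surely no
$s_0-cs_1$ with $c\in k$ vanishes along $g$. By Picard's theorem $s_0/s_1$ is
constant along $g$, which is absurd. So $\kappa(Y)\le0$, and Theorem 1 is proved.

For Theorem 2, let $\Sigma$ be the union of the proper subvarieties defined over
$k$. The current $S_0$ comes from the restriction of $P$ to the curves not
contained in $\Sigma$. This restriction is invariant, so $S_0$ is closed. We
apply Theorem 3 to its components. It remains to compare the counting functions.
Let $\chi\ge0$ be a radial test function of integral $1$. The function
$g\mapsto\sum_{z\in g^{-1}(D)}\chi(z)$, set equal to $0$ on the curves contained
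in $D$, is lower semicontinuous by Hurwitz's theorem. So $\frac\pi2$ times its
mean under $P$ is at most $\liminf\overline N_D(r_j)/r_j^2$. This proves
Theorem 2.

Finally let $D\subset P^n(\C)$ be very general of degree $d>2n$. Its subvarieties
are of general type \cite{E}, so the components lying in $D$ are constant. For a
log resolution $(Y,D_Y)$ of a subvariety of positive dimension not contained in
$D$, the divisor $K_Y+D_Y-(d-2n)H$ is effective \cite{PR}. We apply \eqref{smt}
to each of the other components and integrate. This gives the second corollary.

\section{The Proposition}

\pa{a}{Torsion forms}

An element of a module with connection is \emph{torsion} if its successive
derivatives span a finite dimensional space. The following remark will serve
twice.

\smallskip\noindent
$(*)$ If $Z\subset\Lambda^2E$ is finite dimensional and stable under $\nabla$,
so is the smallest subspace $E'$ with $Z\subset\Lambda^2E'$.
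\smallskip

\noindent Indeed $E'$ is spanned by the contractions of $Z$ with linear forms,
and Leibniz's rule applies.

The module $\Omega$ is finitely generated over the noetherian ring $K[\nabla]$.
So its torsion is finite dimensional. Let $V$ be the space of torsion forms with
$\la\omega,\partial\ra=0$, and $\sigma$ a generator of $\det V$. The map
$V\to\Lambda^2(\Omega/V)$ induced by $d$ is linear and commutes with $\nabla$.
Its image is killed by $i_\partial$, since $i_\partial d\omega=\nabla\omega\in V$.
By $(*)$ this image is zero. Thus $V$ is \emph{integrable}:
$dV\subset V\wedge\Omega$.

We begin with a residue theorem.

\begin{lemma}
Let $b\in K$ have at most a simple pole at almost every place, with integrable
residue. Then $c=\int\operatorname{res}_vb$ is zero.
\end{lemma}

\begin{proof}
Fix a typical $g$ and let $\D_R$ be the disc of radius $R$. Let $C_R$ be the sum
of the polar parts of $b$ in $\D_{4R}$, and $G_R=b-C_R$. By the ergodic theorem
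the moduli of the residues in $\D_{8R}$ add up to $O(R^2)$. Hence
$\int_{\D_{2R}}|C_R|=O(R^3)$, and $G_{2R}-G_R=O(R)$ on $\D_{2R}$. The ergodic
theorem also shows that $b(Rz)/R\to0$ locally in measure, and that
$C_R(Rz)/R\to\pi c\bar z$ in $L^1(\D_1)$.

So there is $\lambda$ such that, for large $R$, we have $|G_R|\le\lambda R$ on
$\D_{2R}$ outside a set of area $\pi R^2/8$. Put
$m(R)=\max_{\D_R}\log^+|G_R/\lambda R|$. The submean inequality on discs of
radius $R$ gives
$$m(R)\le\tfrac18\,m(2R)+O(1).$$
On the other hand $b$ is a quotient of bounded sections, so its characteristic is
$O(R^2)$, and the submean inequality gives $m(R)=O(R^2)$. By iteration $m$ is
bounded. Thus the functions $G_R(Rz)/R$ form a normal family on $\D_1$. They tend
in measure to $-\pi c\bar z$, so $c=0$.
\end{proof}

To use it we need to know that $v(\sigma)$ is finite, and then that it is
integrable.

\begin{lemma}
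We have $v(\sigma)<\infty$ at almost every place.
\end{lemma}

\begin{proof}
We may assume $\partial\ne0$. Let $x$ be a differential transcendence basis of
$K$. By the primitive element theorem \cite{Po}, $K$ is generated as a
differential field by $x$ and one more element $y$. Let $\Phi(x,y)=0$ be the
minimal differential equation of $y$.

Fix a place with $v(\sigma)=\infty$ and put $\theta=t\partial_t$. We use the
recursion of Hurwitz \cite{H}. The linearization of $\Phi$ in $y$ has the form
$t^s(\pi(\theta)+O(t))$ for a polynomial $\pi\ne0$. Take integers
$N'\gg N\gg0$ and write $x=x_0+t^{N'}\xi$, $y=y_0+t^N\eta$. Here $x_0,y_0$ are
the truncations at orders $N',N$, so that $\xi,\eta$ vanish at $0$. Let $w$ be
the list of the coefficients of $x_0,y_0$. The equation becomes
\begin{equation}\label{hur}\pi(N+\theta)\,\eta=t\,\Psi,\end{equation}
where $\Psi$ is a polynomial over $k[w]$ in $t$ and the
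$\theta^i\xi,\theta^i\eta$. Moreover $\pi_i=\pi(N+i)\in k[w]$ is nonzero for
$i\ge1$. Call \emph{type} of the place the ranges of exponents in $x_0,y_0$
together with the ideal of relations of $w$ over $k$. There are countably many
types. So it suffices to show that the places whose expansions have this type
form a null set.

Replace the coefficients of $\xi$ by indeterminates and solve \eqref{hur}. This
solution specializes to the expansion at each place of the type. In particular
the separant of $\Phi$ does not vanish on it, and it defines a differential
embedding $K\to k(w,\xi)((t))$. Let $v^*$ be the associated order.

We claim that $v^*(\sigma)=\infty$. Write $\nabla\sigma=b\sigma$. If
$v^*(\sigma)$ is finite, it equals the residue of $b$. But for large $N$ the two
expansions of $b$ have the same residue, and those of $\sigma$ agree up to that
order. So $v(\sigma)$ would be finite.

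Choose algebraically independent $z_1,\dots,z_d$ among the derivatives of $x,y$,
such that $V$ lies in the span of the $dz_i$. Then
$v^*(dz_1\wedge\dots\wedge dz_d)=\infty$. It follows that the residue field of
$v^*$ on $k(z)$ has transcendence degree $\le d-2$. Otherwise we would find $d$
functions with independent residues, or $d-1$ such functions and one of nonzero
order, and the wedge of their differentials would have finite order.

Put $\varpi_i=\prod_{l\le i}\pi_l^{[i/l]}$. It has degree $O(i\log 2i)$ in $w$.
Note that $\varpi_i\varpi_j$ divides $\varpi_{i+j}$ and that $\pi_i\varpi_{i-1}$
divides $\varpi_i$. By induction on \eqref{hur}, the coefficient of $t^i$ in
$\eta$ is a sum of terms of the following form: a product of at most $i$
coefficients of $\Psi$ and at most $i$ coefficients of $\xi$, divided by a
subproduct of $\varpi_i$.

Fix $\lambda>0$ and let $m\to\infty$. For $p\in k[z]$ of degree $\le m$ and
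$j\le\lambda m$, the coefficient of $t^j$ in $p$ is thus a polynomial in
$(w,\xi)$ of degree $O(m\log m)$, divided by a denominator independent of $p$.
Restrict to those $p$ with $v^*(p)\ge j$. The ratios of their $j$-th coefficients
lie in the residue field. So these coefficients define a rational map whose image
has dimension $\le d-2$ and, by B\'ezout's theorem, degree
$O((m\log m)^{d-2})$. The dimension of their span is at most the sum of this
degree and this dimension. There are $O(m)$ values of $j$ to consider. Hence
$v^*(p)\ge\lambda m$ amounts to $o(m^d)$ linear conditions over $k$, and some
$p\ne0$ satisfies them.

Then $v(p)\ge\lambda m$ at all the places of the type. Everywhere
$v(p)\ge-m\varphi(v)$, where $\varphi=\sum|v(z_i)|$. By \eqref{prod} the type has
measure at most $\frac1\lambda\int\varphi$, and $\lambda$ is arbitrary.
\end{proof}

The next statement is purely algebraic. Section 3 is devoted to its proof.

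\begin{lemma}
Let $F$ be a finitely generated extension of $k$, $V\subset\Omega_F$ an
integrable subspace and $\sigma$ a generator of $\det V$. There are
$h_1,\dots,h_s\in F^*$ such that $|v(\sigma)|\le\sum|v(h_i)|$ for every
$k$-embedding $F\to\C((t))$ with $\la V,\partial_t\ra=0$ and $v(\sigma)<\infty$.
\end{lemma}

By Lemmas 1, 4 and 5, our space $V$ is a bundle. Let $W\subset V$ be stable under
$\nabla$, and let $\tau$ generate $\det W$. We have $\nabla\tau=b\tau$, where $b$
has at most simple poles, with residues $v(\tau)$. By Lemma 3, $\deg W=0$. For
any space $W$ of torsion forms, pairing with $\partial$ embeds $W/(W\cap V)$ in
$K$ and sends $W_v$ into $O_v$. We conclude:

\smallskip\noindent
(A) \emph{Every space of torsion forms is a bundle. If it is stable under
$\nabla$, its degree is $\le0$.}

\pa{b}{An auxiliary polynomial}

Let $y$ be a finite family in $K$. Put $F_j=k(y,y',\dots,y^{(j)})$ and
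$\Omega_j=K\,dF_j$. By differentiating algebraic relations, one finds $j_0$ and a
subfamily $x=(x_1,\dots,x_r)$ of $y$ such that $F_{j+1}=F_j(x^{(j+1)})$ is purely
transcendental of degree $r$ for $j\ge j_0$. Here $r\le\dim X$. For $j>j_0$ the
map $\nabla$ identifies the quotients $\Omega_j/\Omega_{j-1}$ with a single space
$Q$, with basis $dx^{(j)}$. The images in $Q$ of the modules
$\Omega_j\cap\Omega_v$ increase with $j$. Let $Q_v$ be their union.

\begin{lemma}
$Q$ is a bundle of degree $\le0$.
\end{lemma}

\begin{proof}
Assume $r\ge1$. The \emph{symbol} of $u\in F_j^r$ is the matrix $B$ such that
$du=B\,dx^{(j)}$ in $Q$. The derivative $u'$ has the same symbol. Let $q(v)$ be
the order of $\det dx^{(j)}$ with respect to $Q_v$, possibly infinite. Lemma 2
applies to $F_j$ when $j$ is large, depending on $v$. So $q(v)$ is the supremum
of $-v(\det B)$ over the tuples $u$ with entries in $O_v$. We may take $B$ lower
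triangular, by replacing $u$ with $Gu'$ for a suitable
$G\in GL_r(O_v\cap F_j)$. We have to show that $\int q\le0$.

Suppose not. At each place one of the tuples $((x_l^{(j)})^{\pm1})_l$ is
integral. By monotone convergence we find tuples $u^1,\dots,u^s$ with invertible
triangular symbols $B_a$, and a partition $(M_a)$ of the places, such that $u^a$
is integral on $M_a$ and
\begin{equation}\label{neg}\sum_a\int_{M_a}v(\det B_a)<0.\end{equation}
After differentiating, they all belong to the same $F_j$. Let $b_l^a$ be the
diagonal entries of $B_a$. For $i\ge1$ put
$$X_{il}=x_l^{(j+i)},\qquad Y_{il}^a=(u_l^a)^{(i)}/b_l^a .$$
The $X_{il}$ are algebraically independent over $F_j$. Choose a finitely
generated $k$-algebra $R$ with fraction field $F_j$, containing the $u_l^a$ and
the $(b_l^a)^{\pm1}$, and such that $\partial R\subset R+\sum RX_{1l}$. We filter
$R$ by the degree in a set of generators. Let $c$ bound the degrees of the
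$(b^a_l)^{-1}$, and those of the coefficients of the derivatives of the
generators and of the $u_l^a$.

Give $X_{il}$ the weight $w_{il}=(i-1)\Lambda+2cl$, where $\Lambda=3c+4cr$. The
derivation raises the weight of $X_{il}$ by $\Lambda$, and that of a generator by
at most $c+2cr$. By Leibniz's rule, $Y_{il}^a-X_{il}$ is therefore a polynomial
over $R$ of weight $\le w_{il}$ in the variables of smaller weight. Let $E$ be
the space of polynomials over $R$ of weight $\le m$ in the $X_{il}$ with
$i\le J$. For each $a$ it has a basis made of the products
$\rho\prod(Y_{il}^a)^{e_{il}}$ of weight $\le m$, where $\rho$ runs through a
filtered basis of $R$.

Pick an element of this basis at random. As $m\to\infty$, the variables
$w_{il}e_{il}/m$ and $\deg\rho/m$ converge jointly in law to $\zeta_{il}/Z$ and
$\zeta_0/Z$. Here the $\zeta_{il}$ are exponential variables of mean $1$, the
variable $\zeta_0$ follows the gamma law of parameter $\dim R$, and $Z$ is their
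sum plus one more exponential variable; the summands are independent. As
$J\to\infty$ we have $Z\sim rJ$ in probability. The sum
$\sum_i\zeta_{il}/w_{il}$ has mean $\Lambda^{-1}\log J+O(1)$ and bounded
variance. Put $n=m\log J/(rJ\Lambda)$ and fix $\epsilon>0$. For $J$ large, then
$m$ large, a proportion $>1-1/s$ of the basis satisfies
$$\deg\rho\le\epsilon n,\qquad\Big|\sum_ie_{il}-n\Big|\le\epsilon n
\quad(1\le l\le r).$$
So some $p\ne0$ in $E$ is a combination of such elements in each of the $s$
bases. On $M_a$ we have $v(Y_{il}^a)\ge-v(b_l^a)$. This gives
$v(p)\ge-n\,v(\det B_a)-\epsilon n\varphi(v)$, where $\varphi$ is integrable and
independent of $\epsilon,J,m$. For small $\epsilon$, \eqref{neg} then
contradicts \eqref{prod}.
\end{proof}

It follows that \emph{every finite dimensional $W\subset\Omega$ is a bundle}. By
(A) we may assume that $W$ is not torsion. Let $y$ generate $K$, and choose
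$j\ge j_0$ with $W\subset\Omega_j$. Let $l$ be the first integer with
$\nabla^lW\not\subset\Omega_j$. Then $\nabla^l$ induces a nonzero linear map
$W\to Q$ which sends $W_v$ into $Q_v$. We conclude by induction, applied to its
kernel.

\pa{c}{An algebraicity lemma}

For a finite dimensional $W\subset\Omega$, let $W_l$ be the span of
$W,\nabla W,\dots,\nabla^lW$. The map $\nabla^l$ induces a surjective morphism
$W\to W_l/W_{l-1}$. Hence
\begin{equation}\label{min}\mu_{\min}(W_l)\ge\mu_{\min}(W).\end{equation}
Fix $\epsilon>0$ and call $W$ \emph{good} if $\mu_{\min}(W)>-\epsilon$. A sum of
two good subspaces is good. So their union $\Pi$ is a subspace of $\Omega$, and
it is stable under $\nabla$ by \eqref{min}.

\begin{lemma}
$\Pi$ is spanned by exact forms.
\end{lemma}

\begin{proof}
Equip $\Omega/\Pi$ with the image of $\Omega_v$. Each finite dimensional subspace
$W$ of it is a bundle of slope $\le-\epsilon$. Indeed, lift it to
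$\widetilde W\subset\Omega$. If $G$ is good we have
$\mu_{\max}((\widetilde W+G)/G)\le-\epsilon$, since otherwise there would be a
good subspace not contained in $\Pi$. Now let $G$ increase to $\Pi$ and use
monotone convergence.

For good $G$, the differential induces a linear map $G\to\Lambda^2W$ with
$W\subset\Omega/\Pi$. It is a morphism by Lemma 2. By \eqref{tens} its target has
$\mu_{\max}\le-2\epsilon$, so it is zero. Thus $\Pi$ is integrable. Consequently,
if the $dx_\alpha$ form a basis of $\Omega/\Pi$, the dual derivations
$\partial_\alpha$ of $K$ commute. Their field of constants is
$K_0=\{h:dh\in\Pi\}$.

Let $y$ be a finite algebraically independent family in $K$. Let $W$ be the span
of $dy$ in $\Omega/\Pi$ and $\rho$ its dimension. It suffices to show that
$K_0(y)$ has transcendence degree $\le\rho$ over $K_0$. For then $dy$ has the same
rank modulo $K\,dK_0$ as modulo $\Pi$, whatever $y$, and so $\Pi=K\,dK_0$. We
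take $x_1,\dots,x_\rho$ among the $y_i$. The other $\partial_\alpha$ then kill
$y$ and its derivatives.

Let $E=K\otimes k[y]_{\le m}$ be the trivial bundle with the monomials $h_i$ as a
basis. Let $E^l$ consist of the $\sum a_i\otimes h_i$ such that
$\sum a_i\partial^Ih_i=0$ for $|I|<l$. The derivatives of order $l$ define an
injection
$$E^l/E^{l+1}\to\operatorname{Sym}^lW\subset W^{\otimes l}.$$
We claim that it has a pole of order at most $m\varphi(v)$, where
$\varphi=\sum|v(y_i)|$. By the ultrametric Hahn--Banach theorem, an integral
linear form on $W_v$ extends to one on $\Omega/\Pi$, with values in the
completion of $K$ at $v$. This defines a derivation $\delta$ of the completion
which preserves its valuation ring, and on $K$ we have
$\delta=\sum\delta(x_\alpha)\partial_\alpha$. Take $u\in K$ of order
$m\varphi(v)$, and $\sum a_i\otimes h_i\in E^l$ with $a_i\in O_v$. For $l$ such
derivations, $\sum a_i\,\delta_1\cdots\delta_l(uh_i)$ is integral. The terms of
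order $<l$ cancel, and what remains is $u$ times the value of our tensor on
$(\delta_1,\dots,\delta_l)$. This proves the claim.

So $E^l/E^{l+1}$ has slope at most $m\int\varphi-l\epsilon$, by \eqref{tens}. But
the quotient $E/E^\infty$ of a trivial bundle has degree $\ge0$. Hence at least
half of its dimension comes from the indices $l\le2m\int\varphi/\epsilon$, and
$\dim E/E^\infty=O(m^\rho)$. Finally $E^\infty$ is stable under the
$\partial_\alpha$ acting on coefficients. So it is spanned by linear relations
over $K_0$ between the $h_i$. Thus $\dim_{K_0}K_0[y]_{\le m}=O(m^\rho)$, as
required.
\end{proof}

\pa{d}{Conclusion}

Suppose that the Proposition fails. Then some $W\subset\Omega$ has
$\mu_{\min}(W)=\mu>0$. By \eqref{min} and (A), no $W_l$ is stable under $\nabla$.
So $\dim W_l\ge l$ and $\deg W_l\ge l\mu$.

Take $\epsilon<\mu/\dim X$. By Lemma 7 and noetherianity, $\Pi$ is generated over
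$K[\nabla]$ by the differentials of a finite family $y$. With the notation of b),
$\Pi=\bigcup\Omega_j$. Choose a good $G$ and an integer $j_1$ with
$W+\Omega_{j_0}\subset G\subset\Omega_{j_1}$. Then
$\Omega_{j_0+l}\subset G_l\subset\Omega_{j_1+l}$. By Lemma 6 we have
$\deg\Omega_{j_0+l}\le\deg\Omega_{j_0}$. The quotient $G_l/\Omega_{j_0+l}$ has a
filtration with $j_1-j_0$ pieces, each injecting into $Q$. So $\deg G_l$ is
bounded above. But $G_l$ is good and contains $W_l$, so
$$\deg G_l\ge l\mu-\epsilon\dim G_l\ge l(\mu-\epsilon\dim X)-O(1).$$
This contradiction proves the Proposition.

\section{Lemma 5}

We argue by contradiction in an ultraproduct. The limit valuation has finite rank
on $F$, and we pass to its residue fields one level at a time.

\pa{a}{Nonstandard series}

Let $\U$ be a nonprincipal ultrapower, indexed by the integers, of the field of
Puiseux series over $\C$. It is algebraically closed. It has a valuation $\nu$
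with group $\Q$, monomials $t^\gamma$, and the derivation $\theta=t\partial_t$,
whose constants form the ultrapower $C$ of $\C$. The \emph{residue} of an element
with $\nu\ge0$ now means its class in $C$. The residue of $\theta h/h$ is
$\nu(h)$. Let $\mathcal D$ be the ultrapower of the space of $k$-derivations of
$\C$, acting on coefficients. Its elements kill $\Q$, commute with $\theta$ and
do not decrease $\nu$. From now on $\nabla$ is the Lie derivative along $\theta$.

For a convex subgroup $\Delta\subset\Q$, let $\U_\Delta$ be the residue field of
the coarser valuation $\nu$ mod $\Delta$. It inherits all this structure, with
value group $\Delta$ and the same constants. In particular $\U_0=C$.

Consider a finite dimensional module $E$ with connection over $\U_\Delta$, on
which $\mathcal D$ acts by horizontal linear forms. Call it \emph{admissible} if
it has a basis with $\nabla e_i=n_ie_i$, $n_i\in\Q$, and if no nonzero horizontal
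element is killed by all of $\mathcal D$. Such a module is semisimple. So its
submodules are admissible, and so is its quotient by a submodule killed by
$\mathcal D$.

\begin{fact}
Let $\Delta'\subset\Delta$, and let $E^0$ be a lattice in an admissible $E$ for
the valuation $\nu$ mod $\Delta'$. If $E^0$ is stable under $\nabla$ and
$\mathcal D$ is integral on it, then its reduction is admissible over
$\U_{\Delta'}$.
\end{fact}

\begin{proof}
Multiplying the $e_i$ by monomials, we may assume that distinct $n_i$ are
incongruent mod $\Delta$. In each $C$-space $\ker(\nabla-n_i)$ choose a basis
adapted to the filtration by the order in $E^0$. Rescale its vectors by monomials
so that they have order $0$, using the same monomial for vectors of the same
order. Their reductions are eigenvectors. Those with the same eigenvalue are
independent over $C$, and distinct eigenvalues are incongruent mod $\Delta'$. By
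differentiating a shortest linear relation, we see that they are independent over
$\U_{\Delta'}$. So we have a basis of $E^0$ made of eigenvectors. Every
horizontal element of the reduction then lifts to a horizontal element of $E^0$.
The values of $\mathcal D$ on this lift lie in $C$, so they survive reduction.
\end{proof}

\pa{b}{Forms on a valued field}

Assume here that $\Delta$ is the convex hull of $e\mathbf Z$ for some $e>0$. Let
$\Delta'$ consist of the elements infinitesimal with respect to $e$, so that
$\Delta/\Delta'=\mathbf R$. Then $U=\U_\Delta$ has a real absolute value, with
residue field $\bar U=\U_{\Delta'}$. It is spherically complete, by countable
saturation.

Let $\mathcal T$ be the Lie algebra of the $k$-derivations $\xi$ of $U$ with
$|\xi h|\le|h|$ for all $h$. It contains $\theta$ and $\mathcal D$. Any
derivation from a subfield $F$ to $U$ with this bound extends to an element of
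$\mathcal T$. Indeed it extends to the completion. It then extends to the
algebraic closure, which in residue characteristic $0$ is reached by unramified
extensions and extractions of roots. Finally let $F$ be algebraically closed and
$y\notin F$. The conditions on $\xi y$ are $|\xi y-\xi a|\le|y-a|$ for $a\in F$.
They define nested balls, whose intersection is a ball of radius $\dist(y,F)$.

For a form $\omega$ on $U$, let $\|\omega\|_F$ be the supremum of its values on
the elements of $\mathcal T$ which vanish on $F$. Put $\|\omega\|=\|\omega\|_k$.
These are the K\"ahler seminorms (see \cite{Te}). For algebraically closed $F$ we
have just seen that $\|dy\|_F=\dist(y,F)$. By Hahn--Banach, $\|\cdot\|_F$ is the
quotient of $\|\cdot\|$ by $U\,dF$. Finite dimensional subspaces have orthonormal
bases modulo the forms of seminorm $0$. By Cartan's formulas, $\|\cdot\|_F$ is not
increased by $d$, nor by the Lie derivative along an element of $\mathcal T$
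vanishing on $F$. Let $M_F$ be the $\bar U$-space of the $1$-forms with
$\|\omega\|_F\le1$ modulo those with $\|\omega\|_F<1$, and $M=M_k$. For $2$-forms
the same construction gives $\Lambda^2M_F$. The operators $d$ and $\nabla$ pass
to $M$.

A system of \emph{coordinates} $z=(w,x)$ consists of lifts $w$ of a transcendence
basis of $\bar U$ over $k$, and of lifts $x$ of a $\mathbf Q$-basis of the value
group. Let $\kappa$ and $U_0$ be the algebraic closures of $k(w)$ and $k(z)$ in
$U$. The field $\kappa$ maps isomorphically onto $\bar U$. Call \emph{monomial} a
product $cx^a$ with $c\in\kappa$ and $a$ rational. Finite sums of monomials are
dense in $U_0$, and every element of $U^*$ is a monomial plus a smaller term. The
absolute value on $k(z)$ is a Gauss norm, so the $dz/z$ are orthonormal. Their
classes span a subspace
$$A=\Omega_{\bar U}\oplus\bigoplus\bar U\,\frac{dx}x\ \subset M.$$
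It contains the class of every $dh/h$, and that of $dh$ when $|h|\le1$. So it does
not depend on the coordinates, and it is stable under $\nabla$.

Let $F\subset U$ be algebraically closed, of finite transcendence degree over
$k$. We can choose the coordinates so that finitely many of them are coordinates
of $F$. Let $F_0$ be the algebraic closure of the field which these generate. It
has the same residue field and value group as $F$. The other coordinates generate
a Gauss extension of $F$. So $\|\cdot\|_{F_0}=\|\cdot\|_{U_0}$ on the forms
defined over $F$.

\begin{lemma}
The module $M/A$ has no nonzero torsion element.
\end{lemma}

\begin{proof}
Suppose that its torsion $Z$ is nonzero. The differential induces a linear map
$M/A\to\Lambda^2(M/A)$ which commutes with $\nabla$. By $(*)$ we have
$dZ\subset\Lambda^2Z$.

\smallskip\noindent\emph{A closed element.}
The space $Z$ injects into $M_{U_0}$. By Zorn's lemma there is a maximal
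algebraically closed $G\supset U_0$ such that $Z$ injects into $M_G$. Take
$y\in U\setminus G$. By maximality, some nonzero class in $Z$ is represented by a
form $\omega$ with $\|\omega-c\,dy\|_G<1$. We may take for $c$ a monomial. Then
$\|d\omega\|_G<1$. Since $\Lambda^2Z$ injects into $\Lambda^2M_G$, this class is
closed, and so are its derivatives. We obtain a column $\omega$ of forms of norm
$1$, independent in $M/A$, and a matrix $B$ over $\kappa$, such that
$$\|d\omega\|_{U_0}<1,\qquad\|\nabla\omega-B\omega\|_{U_0}<1 .$$
Let $F$ be algebraically closed of finite transcendence degree, with $\omega$
defined over $F$. We choose the coordinates, and then $B$, adapted to $F$.

\smallskip\noindent\emph{A primitive.}
We claim that if $\alpha\in\Omega_F$ and $\|d\alpha\|_{F_0}<1$, then
$\|\alpha-d\Phi\|_{F_0}<1$ for some $\Phi\in F$. We use induction on the
transcendence degree of $F$ over $F_0$, the case $F=F_0$ being trivial. Write $F$
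as the algebraic closure of $G(y)$, with $G\supset F_0$ algebraically closed and
$y\notin G$. The completion of $G(y)$ is algebraically closed, because its value
group is divisible and its residue field is algebraically closed of
characteristic $0$. The distance $\rho$ from $y$ to $G$ is not attained, so each
$1/(y-a)$ expands as a geometric series. Hence $G[y]$ is dense in $F$.

Up to a small form and an exact form, we may thus assume that
$\alpha=\alpha(y)$ is a polynomial in $y$ with coefficients in $\Omega_G$. If
$\rho>0$, take $\xi\in\mathcal T$ vanishing on $G$, with $\xi y\in G$ of absolute
value $\rho$. The Lie derivative of $\alpha$ along $\xi$ is $i_\xi d\alpha$.
Iterating, we get $\rho^j\|\alpha^{(j)}(y)\|_{F_0}\le\|d\alpha\|_{F_0}<1$ for
$j\ge1$. By Taylor's formula, $\|\alpha(y)-\alpha(a)\|_{F_0}<1$ when $a\in G$ and
$|y-a|$ is close enough to $\rho$. This also holds if $\rho=0$. The induction
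hypothesis applies to $\alpha(a)$, and the claim follows.

\smallskip\noindent\emph{The contradiction.}
So $\omega=d\Phi+\alpha$ up to norm $<1$, where $\Phi$ has entries in $F$ and
$\alpha$ has entries in $U\,dF_0$. The distance from $\Phi$ to the columns over
$F_0$ is $1$, and it is not attained. Choose $0<c<1$ such that, for each
coordinate $z$ of $F$, the element $\theta z/z$ is within $c$ of some
$\kappa_z\in\kappa$. Subtracting from $\Phi$ a column over $F_0$, we may assume
$|\Phi|<1/c$, and then $\|\alpha\|<1/c$. As $\nabla(dz/z)=d(\theta z/z)$, we get
$\|\nabla\alpha\|_{U_0}\le c\|\alpha\|<1$. Therefore
$\|d(\theta\Phi-B\Phi)\|_{U_0}<1$. This means that $\theta\Phi-B\Phi$ is a
\emph{finite} sum of monomials, up to a term of size $<1$.

Now subtract successive leading terms from $\Phi$. We get an \emph{infinite}
sequence of columns of monomials $m_j$ over $F_0$, with
$1/c>|m_1|>|m_2|>\dots>1$. Put $\theta_0=\sum\kappa_z\,z\partial_z$. On $F_0$ this
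derivation preserves the exponent of a monomial, and it differs from $\theta$ by
a derivation of norm $\le c$. Comparing terms, we find $\theta_0m_j=Bm_j$ for all
large $j$. Put $\gamma_j=\nu(m_j)$. The reduction of $t^{-\gamma_j}m_j$ is then an
eigenvector of $\theta-B$ over $\bar U$, with eigenvalue $-\gamma_j$. These
eigenvalues are incongruent mod $\Delta'$, so the eigenvectors are independent
over $\bar U$. There cannot be infinitely many of them.
\end{proof}

\pa{c}{The induction}

Let $F\subset\U_\Delta$ be algebraically closed, of finite transcendence degree
over $k$. Let $V\subset\Omega_F$ be integrable and killed by $\theta$, and assume
that $\U_\Delta\otimes V$ is admissible. We show that there is a field $C_0$
between $k$ and $C$, linearly disjoint from $k(\Q)$ over $k$, with two
properties.

\smallskip
1) Every $h\in F$ with $dh\in V$ belongs to $C_0$.

2) Let $\beta\in\Omega_F$ satisfy $d\beta\in V\wedge\Omega_F$, and put
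$b=\la\beta,\theta\ra$. If $\nu(b)\ge0$, the residue of $b$ lies in the
$C_0$-span of $\Delta$.
\smallskip

\noindent They imply a third one.

\smallskip
3) If this residue lies in $\Q$, then it lies in $\Delta$.
\smallskip

\noindent Indeed, by linear disjointness it is then a combination of elements of
$\Delta$ with coefficients in $k$, and these are standard complex numbers.

We use induction on the transcendence degree of $F$. We may first replace
$\Delta$ by the convex hull of $\nu(F^*)$. For $F$ embeds in the corresponding
residue field, and the Fact applies to the lattice spanned by $V$. This does not
affect 1), because $dh\in V$ implies $\theta h=0$, that is $h\in C$.

If $\Delta=0$, take $C_0=\{h\in F:dh\in V\}$. By admissibility, a transcendence
basis of $C_0$ has differentials which are independent as functions on
$\mathcal D$. So it remains algebraically independent over $k(\Q)$. As $k$ is
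algebraically closed, this gives linear disjointness. In 2) we have $b=0$.

If $\Delta\ne0$ we are in the situation of b), since $\nu(F^*)$ has finite rank.
Put $E=U\otimes V$ and let $\bar E\subset M$ be its reduction. It is admissible by
the Fact, and it lies in $A$ by Lemma 8. It is killed by $\theta$ and satisfies
$d\bar E\subset\bar E\wedge A$. Let $\bar F$ be the residue field of $F$, and
$A_F$ the $\bar F$-span of the $dz/z$ for the coordinates of $F$. The derivations
$z\partial_z$ of the other coordinates extend so as to vanish on $F$. So an element
of $A$ which comes from $U\otimes\Omega_F$ lies in $\bar U\otimes A_F$.

Contracting the differential of such an element with a derivation of $\bar U$
over $\bar F$ amounts to differentiating its coefficients. By integrability,
$\bar E$ is stable under this operation. So $\bar E=\bar U\otimes\bar V$ for some
$\bar V\subset A_F$. The space $V'=\bar V\cap\Omega_{\bar F}$ satisfies our
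hypotheses in $\U_{\Delta'}$, and $\bar F$ has smaller transcendence degree. Let
$C_0$ be the field given by induction. Property 1) follows at once from the same
property for $V'$.

Before proving 2), let us check that
\begin{equation}\label{log}
dc/c\notin\bar E+\Omega_{\bar U}\quad\text{for }c\in U^*,\ |c|\ne1.
\end{equation}
Otherwise $|c|$ lies in $|F^*|$, and we may take $c$ in $F$. Then $dc/c$ is
congruent mod $\bar V$ to some $\beta'\in\Omega_{\bar F}$. We have
$d\beta'\in V'\wedge\Omega_{\bar F}$, and the residue of $\la\beta',\theta\ra$ is
$\nu(c)\notin\Delta'$. This contradicts 3) for $V'$.

Now take $\beta$ as in 2). Add to it an element of $E$ so that its norm $s$ is
minimal. This does not change $b$, and $d\beta$ stays in $E\wedge\Omega_U$. By
Cartan's formula, $\nabla\beta\in db+E$. Take $c=1$ if $s\le1$, and $|c|=1/s$
otherwise. The class $\alpha\in M$ of $c\beta$ satisfies
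$\nabla\alpha\in\bar U\alpha+A$, because $|b|\le1$. By Lemma 8, $\alpha$ lies in
$A$. Moreover
\begin{equation}\label{tw}
d\alpha\equiv\frac{dc}c\wedge\alpha\mod\bar E\wedge A.
\end{equation}
Write $\alpha\equiv\beta'+\sum\lambda_i\,dx_i/x_i$ mod $\bar E$, where
$\beta'\in\Omega_{\bar U}$ and the $dx_i/x_i$ are independent mod
$\bar E+\Omega_{\bar U}$.

Suppose $s>1$. By \eqref{log} we may take $x_1=c$. Then \eqref{tw} gives
$\lambda_i=0$ for $i>1$ and $\beta'\equiv-d\lambda_1$. As $s$ is minimal,
$\alpha\notin\bar E$, so $\lambda_1\ne0$. But $\la\alpha,\theta\ra=0$ since
$|cb|<1$. So $\theta\lambda_1/\lambda_1$ is the reduction of $\theta c/c$. Taking
residues we get $\nu(c)=\nu(\lambda_1)\in\Delta'$, which is absurd.

So $c=1$ and $\alpha$ is closed mod $\bar E$. By the descent argument used above,
its class mod $\bar E$ is defined over $\bar F$. We may therefore take
$x_i\in F$, $\lambda_i\in\bar F$ and $\beta'\in\Omega_{\bar F}$. Now \eqref{tw}
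says that $d\lambda_i\in V'$ and $d\beta'\in V'\wedge\Omega_{\bar F}$. By
induction the $\lambda_i$ lie in $C_0$. The residue of $b$ is that of
$\la\beta',\theta\ra$ plus $\sum\lambda_i\nu(x_i)$. So 2) for $V'$ gives 2)
for $V$.

\pa{d}{Conclusion}

Suppose that Lemma 5 fails, and let $h_1,h_2,\dots$ enumerate $F^*$. There is a
sequence of embeddings as in its statement with
$|v_j(\sigma)|>j\sum_{i\le j}|v_j(h_i)|$. They define an embedding $F\to\U$,
which we extend to the algebraic closure of $F$. The sequence $v_j(\sigma)$
defines an element $n\in\Q$ outside the convex hull $\Delta$ of $\nu(F^*)$.

Each expansion of $\sigma$ is nonzero and does not involve $dt$. So there are
$\dim V$ elements of $\mathcal D$ on which $\sigma$ does not vanish. The dual
basis of $\U\otimes V$ is horizontal, and this module is admissible. By the Fact,
so is $\U_\Delta\otimes V$.

By integrability $d\sigma=\beta\wedge\sigma$ for some $\beta\in\Omega_F$, and then
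$d\beta\in V\wedge\Omega_F$. We have $\nabla\sigma=b\sigma$ with
$b=\la\beta,\theta\ra$. In the $j$-th embedding this gives
$b=v_j(\sigma)+O(t)$. So $\nu(b)\ge0$ and the residue of $b$ is $n$. By 3) we get
$n\in\Delta$, a contradiction. \qed

\end{document}
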